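# Extremes of stationary approximations of log-correlated Gaussian fields: Classification of the limit laws of the maximum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an arbitrary sequence of stationary Gaussian fields on the discrete $d$-dimensional torus whose covariances converge, away from the diagonal, to a logarithmic kernel. At microscopic and mesoscopic distances we assume only that the covariance is at most a constant multiple of the logarithm. We prove that the centred maximum is tight and determine all of its limit laws. Each is a Gumbel law shifted by the logarithm of the mass of a Gaussian multiplicative chaos with parameter $\beta\in(0,\sqrt{2d}]$, and the extreme peaks form the corresponding Cox process. Two bounds, which coincide in the standard examples, express $\beta$ through the leading order of the covariance. The proof rests on log-concavity and requires no knowledge of the centring.

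## 1. Introduction

The centred maximum of a log-correlated field is expected to converge to a randomly shifted Gumbel variable, whatever the details of the model [9]. This is known for branching processes, for the two-dimensional discrete Gaussian free field (DGFF) and for Gaussian fields close to it. Fels and Hartung [15] obtained a limit of this form for the scale-inhomogeneous DGFF with weak correlations. There the shift is subcritical, and the variance at intermediate scales leaves no trace in the limit.

The existing proofs follow an extremal point through all scales, and therefore need a precise description of the covariance at each of them. We show that for stationary fields no such description is necessary. The microscopic and mesoscopic structure enters the limit through a single number.

### 1.1. The log-correlated field and its chaos

Let $\mathbb T=(\mathbb R/\mathbb Z)^d$, $d\ge1$, and let $|x|$ be the Euclidean distance from $x$ to $0$ on $\mathbb T$. Fix a function $R_0$ that is smooth off $0$ and equals $\log(1/|x|)$ near $0$. A positive definite kernel $R$ is *logarithmic* if $R-R_0\in H^s(\mathbb T)$ for some $s>d/2$.

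Let $X$ be the centred Gaussian distribution with covariance $R(x-y)$, and $X_\varepsilon$ its mollification at scale $\varepsilon$. For $0<\beta\le\sqrt{2d}$, the Gaussian multiplicative chaos is the limit in probability
$$\mathcal M_\beta(dz)=\lim_{\varepsilon\to0}a_\varepsilon\, e^{\beta X_\varepsilon(z)-\frac{\beta^2}{2}\operatorname{Var}X_\varepsilon(z)}dz,$$
where $a_\varepsilon=1$ if $\beta<\sqrt{2d}$, and $a_\varepsilon=\sqrt{\log(1/\varepsilon)}$ if $\beta=\sqrt{2d}$.

### 1.2. Stationary lattice fields

Let $\mathbb T_N=(N^{-1}\mathbb Z/\mathbb Z)^d$. A centred Gaussian field $\phi^N$ on $\mathbb T_N$ is *stationary* if $\mathbb E[\phi^N(v)\phi^N(w)]=R_N(v-w)$. We write
$$M_N=\max\phi^N,\qquad m_N=\mathbb EM_N,\qquad |x|_N=|x|\vee N^{-1},$$
and let $\tau_N$ be a uniformly chosen maximiser.

Let $\mathcal U$ be the space of upper semicontinuous functions $u:\mathbb T\to[-\infty,\infty)$, $u\not\equiv-\infty$, with the Hausdorff distance between the sets $\{(z,y):0\le y\le e^{u(z)}\}$. Convergence in $\mathcal U$ means convergence of $\max(u+f)$ for every $f\in C(\mathbb T)$. The sets $\{|\max u|\le C\}$ are compact. We record the extremes by
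$$u_N=\phi^N-m_N\ \text{ on }\mathbb T_N,\qquad u_N=-\infty\ \text{ elsewhere}.$$
In this topology each cluster of high points is represented by its peak. Convergence of $\phi^N$ to $X$ will mean convergence of the Fourier coefficients.

**Definition 1.1** (Scale-inhomogeneous DGFF on the torus). Let $d=2$, let $p^N_t$ be the kernel of the random walk on $\mathbb T_N$ that jumps to each neighbour at rate $N^2$, and put $q^N_t(x)=N^2p^N_t(0,x)-1$. For bounded measurable $\sigma:[0,1]\to[0,\infty)$, let $\psi^N$ be the stationary Gaussian field with covariance
$$2\pi\int_0^\infty\sigma^2(\lambda_t)\,q^N_t(x)\,dt,\qquad\lambda_t=\Big(\frac{\log(1/t)}{2\log N}\Big)_+\wedge1.$$
We write $\mathcal I_{\sigma^2}(s)=\int_0^s\sigma^2$. For $\sigma\equiv1$, $\psi^N$ is the zero-average DGFF.

## 2. Main results

**Assumption 1.** The fields $\phi^N$ are stationary, and there are $A<\infty$ and a logarithmic kernel $R$ such that

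- **(A1)** $R_N(x)\le A\log(2+1/|x|_N)$ for all $N$ and $x\in\mathbb T_N$;
- **(A2)** $\max_{x\in\mathbb T_N,\,|x|\ge\delta}|R_N(x)-R(x)|\to0$ for every $\delta>0$.

The constant $A$ is arbitrary. At distances tending to zero, $R_N$ may be anisotropic, oscillate, change sign and depend on $N$ in any way.

**Theorem 2.1.** *Under Assumption 1, the sequence $(\phi^N,u_N)$ is tight. For each subsequential limit $(X,u)$ there is a deterministic $\beta\in(0,\sqrt{2d}]$ such that, given $X$, the set $\{(z,u(z)):u(z)>-\infty\}$ is a Poisson point process with intensity*
$$c_\beta\,\mathcal M_\beta(dz)\otimes\beta e^{-\beta h}dh.$$
*Here $\log c_\beta=-\gamma_E-\mathbb E\log\mathcal M_\beta(\mathbb T)$, and $\gamma_E$ is Euler's constant. In particular, along the subsequence,*
$$\mathbb P(M_N-m_N\le x)\to\mathbb E\exp\big(-c_\beta\mathcal M_\beta(\mathbb T)e^{-\beta x}\big),\qquad x\in\mathbb R,\tag{2.1}$$
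*and $\tau_N$ converges to a sample from $\mathcal M_\beta/\mathcal M_\beta(\mathbb T)$.*

The next theorem locates $\beta$. For $r\in N^{-1}\mathbb N$, let $V_N(r)$ be the variance of the average of $\phi^N$ over a lattice cube with $(rN)^d$ points. Set
$$A^+=\lim_{\delta\to0}\limsup_{N\to\infty}\max_{|x|\le\delta}\frac{R_N(x)}{\log(1/|x|_N)},\qquad A^-=\lim_{\delta\to0}\liminf_{N\to\infty}\max_{r\le\delta}\frac{V_N(r)}{\log(1/r)}.$$

**Theorem 2.2.** *Every $\beta$ in Theorem 2.1 satisfies*
$$\sqrt{2d/A^+}\le\beta\le\sqrt{2d/A^-}.$$
*Hence the whole sequence $(\phi^N,u_N)$ converges if $A^+=A^-$. If $A^+=1$, it converges with $\beta=\sqrt{2d}$.*

Thus (A2) and the one-sided bound $R_N(x)\le(1+o(1))\log(1/|x|_N)$ already give convergence to the critical law. Tightness follows from a non-asymptotic inequality, which does not use (A2).

**Theorem 2.3.** *Every stationary Gaussian field on $\mathbb T_N$ that satisfies (A1) has*
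$$\operatorname{Var}M_N\le C_dA,\qquad\mathbb P\big(|M_N-m_N|>t\sqrt{C_dA}\big)\le e^{1-t}\quad(t\ge0),$$
*where $C_d$ depends only on $d$.*

Every $\beta\in(0,\sqrt{2d}]$ occurs. Indeed, restrict $X_{1/N}$ to $\mathbb T_N$ and add i.i.d. Gaussian noise of variance $(2d/\beta^2-1)\log N$; then $A^\pm=2d/\beta^2$. Alternating between two values shows that subsequences are needed in Theorem 2.1. Noise of variance $(\log N)^4$ shows that (A1) cannot be omitted.

**Corollary 2.4.** *Let $\psi^N$ be as in Definition 1.1, with $\sigma$ continuous at $0$ and $\sigma(0)>0$. Put $\bar\sigma^2=\sup_{0<s\le1}\mathcal I_{\sigma^2}(s)/s$ and $\beta=2\sigma(0)/\bar\sigma$. Then*
$$\mathbb P\big(\max\psi^N-\mathbb E\max\psi^N\le x\big)\to\mathbb E\exp\big(-c_\beta\mathcal M_\beta(\mathbb T)e^{-2x/\bar\sigma}\big),$$
*where $\mathcal M_\beta$ is the chaos of the zero-average free field on $\mathbb T$.*

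Weak correlations give $\bar\sigma=1$, and decreasing variances give the critical value $\beta=2$.

**Corollary 2.5.** *Let $d=1$ and $R(x)=-\log|2\sin\pi x|$. The limit laws of $M_N-m_N$ that are possible under Assumption 1 are exactly those of*
$$\beta^{-1}G+\tfrac12\beta\,G',\qquad0<\beta\le\sqrt2,$$
*where $G,G'$ are independent standard Gumbel variables centred at their means.*

### 2.1. Related work

For the DGFF, tightness is due to Bramson and Zeitouni [7], convergence in law to Bramson, Ding and Zeitouni [6], and the Cox structure to Biskup and Louidor [4]. Madaule [24] treated star-scale invariant fields. Ding, Roy and Zeitouni [11] proved convergence when the covariance equals the logarithm up to a bounded error and converges at both the microscopic and the macroscopic scale. Schweiger and Zeitouni [30] extended this to random environments.

The scale-inhomogeneous DGFF was introduced by Arguin and Zindy [2]. For finitely many scales, Arguin and Ouimet [1] found the leading order of the maximum, and Fels [14] the correction and the tails. Fels and Hartung [15, 16] proved convergence of the maximum and of the extremal process for weak correlations. For variable-speed branching Brownian motion, see Bovier and Hartung [5] for weak correlations, and Maillard and Zeitouni [25] for decreasing variance. Xie [33] recently proved tightness for fields whose variance decays polynomially in the scale index.

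For general stationary fields, Chatterjee [10] and Tanguy [32] bound the variance of the maximum by hypercontractivity. For the DGFF this method gives $O(\log\log N)$. Limits with a Gaussian shift were found by Mittal and Ylvisaker [26]; see also Li and Muirhead [22]. The case $\beta=\sqrt2$ of Corollary 2.5 is the law predicted by Fyodorov and Bouchaud [17].

Unlike [11, 15], we need exact stationarity, so fields with Dirichlet boundary conditions are not covered. We also make no statement on the expansion of $m_N$ or on the shape of the clusters. Assumption 1 determines neither.

### 2.2. Outline of proof

Seen from its maximiser, a stationary Gaussian field is a Gaussian vector conditioned on a convex cone. We use this observation twice.

First, it makes the law of the maximum log-concave. A variant holds at every scale if the maximum is localised by a parabola, as in the study of Burgers turbulence [18]. If the maximum had a heavy tail, log-concavity would control the whole tail of the maximum of a small box. Two nearby boxes would then rarely both be extremal, and the heavy tail would pass to the next scale. At the lattice scale it would contradict the Gaussian tail of one site. This proves Theorem 2.3 and the lower bound in Theorem 2.2.

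Given tightness, we show that each limit is conditionally Poisson, and that adding a function to $X$ adds the same function to $u$. The second use of the cone is through the Brascamp–Lieb inequality, which shows that the thickness of $X$ at the maximiser is a deterministic number $\beta$. A Cameron–Martin shift then forces the intensity to be $Z(dz)\otimes\beta e^{-\beta h}dh$. Perturbations of the field are used for a related purpose in [4, 15].

The measure $Z$ satisfies $Z_{X+f}=e^{\beta f}Z_X$. Shamov [31] showed that this identity characterises subcritical chaos when the mean is finite. No moment is available here. We show instead that $Z$ automatically has finite mean below a linear barrier, which identifies it in the critical case as well. This step is a continuum counterpart of the uniqueness theorem of Durrett and Liggett [13], and it uses the barrier truncation of [12, 21].

*Outline of the paper:* Section 3 introduces auxiliary fields. Theorems 2.3, 2.1 and 2.2 are proved in Sections 4, 5 and 6, respectively. Appendix A collects Gaussian tools, and Appendix B identifies $Z$.

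## 3. Auxiliary processes

### 3.1. The star-scale invariant field

Let $\omega\ge0$ be a smooth radial function supported in $B(0,1/8)$, with $\int\omega^2=1$, and put $\kappa=\omega*\omega$. Let $W$ be white noise on $\mathbb T\times(0,\infty)$, with filtration $(\mathcal F_t)$, and set
$$X^*_t(z)=\int_0^t\!\!\int e^{ds/2}\omega(e^s(z-y))\,W(dy,\mathrm ds),\qquad\mathcal E_t(z)=e^{\beta X_t^*(z)-\beta^2t/2}.$$
Each $t\mapsto X^*_t(z)$ is a standard Brownian motion. Increments after time $s$ are independent at points at distance at least $e^{-s}$. The limit $X^*$ has covariance $R^*(x)=\int_0^\infty\kappa(e^sx)\,\mathrm ds$. The function $R^*-R_0$ is smooth, and $\hat R^*(\xi)\ge c(1+|\xi|)^{-d}$.

Let $\mathcal M^*_\beta$ be the chaos of $X^*$. We use the following known facts [3, 12], which are also collected in [21, Sections 1–2]. They are local, so they apply on the torus. Almost surely:

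- **(F1)** $\max X^*_t-\sqrt{2d}\,t\to-\infty$.
- **(F2)** If $\beta<\sqrt{2d}$, then $\mathcal E_t\,dz\to\mathcal M^*_\beta$. If $\beta=\sqrt{2d}$, then $\mathcal E_t\,dz\to0$, and $(\beta t-X^*_t)\mathcal E_t\,dz$ converges to a constant multiple of $\mathcal M^*_\beta$.

In the spirit of [19], couple $X$ to $W$ by $\hat X(\xi)=(\hat R(\xi)/\hat R^*(\xi))^{1/2}\hat X^*(\xi)$. The Fourier coefficients of $\Theta=X-X^*$ have variances at most $|\hat R-\hat R^*|$. By Cauchy–Schwarz,
$$\sum_\xi(1+|\xi|)^\delta\,|\hat R(\xi)-\hat R^*(\xi)|<\infty\quad\text{for some }\delta>0.\tag{3.1}$$
So $\Theta$ is continuous, and by the Itô–Nisio theorem its Fourier series converges uniformly almost surely. Moreover, $\mathcal M_\beta$ is a constant multiple of $e^{\beta\Theta}\mathcal M^*_\beta$.

**Lemma 3.1.** *Let $\Delta_j=X^*_j-X^*_{j-1}$ and $J_j(z)=\sup_{B(z,e^{-j})}(|\Delta_j|+e^{-j}|\nabla\Delta_j|)$. Then $\mathbb E\sup_z\sum_{j\le n}J_j(z)\le Cn$.*

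*Proof.* After doubling the radii, it suffices to take $z$ in a net of $Ce^{dn}$ points. For fixed $z$ the summands are independent. By scaling, their exponential moments are bounded uniformly in $j$. Thus $\mathbb E\exp(\sup_z\sum_jJ_j(z))\le e^{Cn}$, and Jensen's inequality applies. ∎

### 3.2. Covariance estimates

Let $S_K$ be the Fourier projection onto $|\xi|_\infty\le K$. For $N>2K$ we regard $S_K\phi^N$ as a trigonometric polynomial on $\mathbb T$. It is independent of $\phi^N-S_K\phi^N$. Let $\rho_K\ge0$ be the approximate identity with $\hat\rho_K(\xi)=\kappa(\xi/K)$, and put $v_K=(R*\rho_K)(0)$. For lattice functions, convolution with $\rho_K$ means the same Fourier multiplier.

**Lemma 3.2.** *Under Assumption 1:*

1. *$\hat R_N(\xi)\to\hat R(\xi)$ for every $\xi$.*
2. *$v_K=\log K+O(1)$. The functions $R*\rho_K$ are uniformly bounded below, and converge to $R$ uniformly away from $0$.*
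3. *$\mathbb E\max|X*\rho_K-X^*_t|=O(\sqrt t)$ for $K=\lceil e^t\rceil$.*
4. *$\sum_\xi\kappa(\xi/K)\hat R(\xi)(\xi\cdot x)^2\ge cK^2|x|^2$ for large $K$ and all $x\in\mathbb R^d$.*

*Proof.* The tent function $\chi(x)=\prod_i(1-|x_i|/\delta)_+$ is positive definite, so $\sum_xR_N\chi\ge0$. By (A1),
$$N^{-d}\sum_x|R_N|\chi\le2N^{-d}\sum_x(R_N)_+\chi\to0$$
as $N\to\infty$ and then $\delta\to0$. Together with (A2), this gives 1.

Item 2 holds because $R-R_0$ is continuous and $\hat\kappa$ is a Schwartz function. For 3, the variance of $X^**\rho_K$ and its covariance with $X_t^*$ are both $t+O(1)$. Their difference therefore has bounded variance, and its gradient has variance $O(e^{2t})$. Now use Lemma A.2 and $\mathbb E\max|\Theta|<\infty$. Item 4 holds for $R^*$, and by (3.1) the replacement of $R^*$ by $R$ costs $o(K^2)|x|^2$. ∎

## 4. Proof of Theorem 2.3

In this section $\phi\not\equiv0$ is any stationary Gaussian field on $\mathbb T_N$, with covariance $R_N$, maximum $M$, mean $m=\mathbb EM$ and uniformly chosen maximiser $\tau$. Write $M(B)$ for the maximum over $B\cap\mathbb T_N$. Let $r_k=2^{-k}$, and let $\mathcal N_k(\Gamma)$ be the least number of sets of diameter at most $r_k$ that cover $\Gamma$. Put
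$$\Gamma_x=\{v:\phi(v)>m+x\},\qquad n_k(x)=\mathbb E\,\mathcal N_k(\Gamma_x).$$
Extend $\phi$ periodically to $N^{-1}\mathbb Z^d$, and define
$$H_k(x)=r_k^{-d}\int_{[0,1]^d}\mathbb P\Big(\max_v\big(\phi(v)-|v-z|^2/r_k^2\big)>m+x\Big)dz.$$

**Lemma 4.1.**

1. *The field $\phi(\tau+\cdot)$ has the law of $\phi$ conditioned on the convex cone $\{\phi(v)\le\phi(0)\ \forall v\}$. In particular, $M$ has a log-concave law.*
2. *$H_k$ is log-concave.*
3. *There are $c_0,C>0$, depending only on $d$, such that for $k\ge1$,*
$$c_0\,n_k(x+1)\le H_k(x)\le C\sum_{j\ge0}(j+1)^{d/2}n_k(x+j).\tag{4.1}$$
*If $r_k\ge1/N$ and $\operatorname{diam}B\le r_k$, then*
$$\mathbb P(M(B)>m+x)\le Cr_k^d\,n_k(x).\tag{4.2}$$

*Proof.* Almost surely, the maximisers form one coset of the subgroup $\{v:R_N(v)=R_N(0)\}$. Summing over the position of $\tau$ and using stationarity gives the conditional law. This law is log-concave, and $M$ is a linear functional under it.

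For fixed $\phi$ and almost every $z$, the maximiser in the definition of $H_k$ is unique. Sum over its position and translate it to the origin:
$$H_k(x)=\frac{N^d}{r_k^d}\int_{\mathbb R^d}\mathbb P\Big(\phi(0)-\frac{|z|^2}{r_k^2}>m+x,\ \ \phi(v)-\phi(0)\le\frac{|v|^2-2v\cdot z}{r_k^2}\ \ \forall v\Big)dz.$$
The constraints define a convex set in $(\phi,z,x)$. Theorem A.3(1) gives 2.

The set of $z$ counted in $H_k(x)$ contains the open $r_k$-neighbourhood of $\Gamma_{x+1}$. It is contained in the union over $j\ge0$ of the $r_k\sqrt{j+1}$-neighbourhoods of $\Gamma_{x+j}$. Comparing volumes gives (4.1). Finally, at most $C(Nr_k)^d\mathcal N_k(\Gamma_x)$ lattice translates of $B$ meet $\Gamma_x$, which gives (4.2). ∎

The next lemma decouples two maxima using only an upper bound on their cross-covariance. Its proof adapts Neveu's martingale proof of hypercontractivity [27].

**Lemma 4.2.** *Suppose $R_N(v-w)\le\varrho$ for $v\in B_1$ and $w\in B_2$. Let $\mu>0$, $p\in[1/2,1]$ and $F_i=e^{\mu(M(B_i)-m)}$. Then*
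$$\mathbb E(F_1F_2)^p\le e^{p(2p-1)\mu^2\varrho}\,(\mathbb EF_1\,\mathbb EF_2)^p.$$

*Proof.* Realise $\phi$ as the value at time $1$ of a Brownian motion $(\phi_t)$ in $\mathbb R^{\mathbb T_N}$. Let $F_i(t)$ be the martingale with final value $F_i$. The Clark–Ocone formula gives
$$dF_i(t)=\mu F_i(t)\sum_v\pi^i_t(v)\,d\phi_t(v),$$
where $\pi_t^i$ is a probability vector on $B_i$. Put $a_{ij}=\sum_{v,w}\pi^i_t(v)\pi^j_t(w)R_N(v-w)$. Then $a_{12}\le\varrho$, and positive definiteness gives $a_{11}+a_{22}\ge2a_{12}$. By Itô's formula, the drift of $(F_1(t)F_2(t))^p$, divided by its value, is
$$\mu^2\Big(p^2a_{12}-\frac{p(1-p)}2(a_{11}+a_{22})\Big)\le\mu^2p(2p-1)a_{12}\le\mu^2p(2p-1)\varrho.$$
So $e^{-\mu^2p(2p-1)\varrho t}(F_1(t)F_2(t))^p$ is a supermartingale. ∎

**Proposition 4.3.** *Let $b,c>0$ and $\alpha\in(0,1)$. There is $b'=b'(d,b,c,\alpha)$, and for each $\lambda>0$ there is $k_*=k_*(d,b,c,\alpha,\lambda)$, with the following property. Suppose that $k_0\ge k_*$, $N\ge2^{k_0}$, and*
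$$R_N(v)\le\frac{2d\alpha}{\lambda^2}\log\frac1{|v|_N}\quad(|v|\le2r_{k_0}),\qquad n_{k_0}(x)\le be^{-cx}\quad(x\ge0).\tag{4.3}$$
*Then $\mathbb P(M>m+L+1)\le b'e^{-\lambda L}$ for all $L>0$.*

It is important that $b'$ does not depend on $\lambda$.

*Proof.* Choose $p\in(1/2,1]$ with $2\alpha p<1$. Since
$$2p-2\alpha p(2p-1)=1+(2p-1)(1-2\alpha p)>1,$$
there are $q\in(0,1)$ and $\eta>0$, depending only on $d$ and $\alpha$, with
$$2dpq-2d\alpha p(2p-1)=d+2\eta.\tag{4.4}$$
With the constants of (4.1), set
$$\vartheta=\frac\eta{d+2\eta},\qquad b_1=2bC\sum_{j\ge0}(j+1)^{d/2}e^{-\vartheta cj},\qquad b'=\max(b_1/c_0,\,2b).$$
Suppose, for a contradiction, that for some $L>0$
$$\mathbb P(M>m+L+1)>b'e^{-\lambda L}.\tag{4.5}$$
We prove by induction that
$$n_k(x)\le2b\,e^{-\vartheta cx},\qquad x\ge0,\tag{4.6}$$
from $k=k_0$ up to the first $k$ with $r_k<1/N$. Assume (4.6) for some $k$ with $r=r_k\ge1/N$. Below, $C'$ depends only on $d,b,c,\alpha,\lambda$.

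*Step 1: one box.* By (4.1) and (4.6), $H_k(0)\le b_1$. Since $n_k(x)\ge\mathbb P(M>m+x)$, (4.1) and (4.5) give $H_k(L)>b_1e^{-\lambda L}$. Let $-\lambda_k$ be the right derivative of $\log H_k$ at $0$. By concavity,
$$H_k(x)\le b_1e^{-\lambda_kx}\quad\text{for all }x\in\mathbb R,$$
and therefore $\lambda_k<\lambda$. For large $k_*$ we have $H_k(-\infty)=r^{-d}>b_1$, so $\lambda_k>0$.

By (4.1) and (4.2), every set $B$ of diameter at most $r$ now satisfies $\mathbb P(M(B)>m+x)\le C'r^de^{-\lambda_kx}$ for all real $x$. Integrating the minimum of this bound and $1$ gives
$$\mathbb E\,e^{q\lambda_k(M(B)-m)}\le\frac{(C'r^d)^q}{1-q}.\tag{4.7}$$

*Step 2: two boxes.* Partition $\mathbb T$ into $O(r^{-d})$ equal cubes of diameter at most $r/8$. Call two cubes *linked* if they contain lattice points at a distance in $(r/2,r]$. There are $O(r^{-d})$ linked pairs, and all distances between linked cubes lie in $[r/4,2r]$. Apply Lemma 4.2 with $\mu=q\lambda_k$ and $\varrho=2d\alpha\lambda^{-2}\log(4/r)$. By Markov's inequality, (4.7) and (4.4), linked cubes satisfy
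$$\mathbb P\big(M(B_1)>m,\ M(B_2)>m\big)\le C'r^{d+2\eta}.$$
Let $T(x)$ be the expected number of linked pairs in which both cubes meet $\Gamma_x$. For $x\ge0$ we obtain $T(x)\le C'r^{2\eta}$. We also have
$$T(x)\le Cr^{-d}\,\mathbb P(M>m+x)\le C'r^{-d}e^{-cx}.$$
The geometric mean of these bounds, with weights $1-\vartheta$ and $\vartheta$, gives $T(x)\le C'r^\eta e^{-\vartheta cx}$.

*Step 3: the next scale.* Take an optimal cover of $\Gamma_x$ by subsets of diameter at most $r$. Remove all points that have another point of $\Gamma_x$ at a distance in $(r/2,r]$. What remains of each set has diameter at most $r/2$. The removed points are covered by the cubes counted in $T(x)$. Hence
$$n_{k+1}(x)\le n_k(x)+C'r_k^\eta\,e^{-\vartheta cx}.$$
If $k_*$ is so large that $C'\sum_{k\ge k_*}r_k^\eta\le b$, summing these inequalities closes the induction.

*Step 4: the lattice scale.* When $r_k<1/N$, (4.6) gives $N^d\,\mathbb P(\phi(0)>m)\le2b$. Put $s^2=R_N(0)$. Since $N\ge2^{k_*}$ is large and $\alpha<1$, we get $m/s\ge\sqrt{2d\alpha\log N}$. By (4.3), $m/s^2\ge\lambda$. Therefore
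$$\mathbb P(M>m+L)\le N^d\,\mathbb P(\phi(0)>m)\,e^{-Lm/s^2}\le2be^{-\lambda L},$$
which contradicts (4.5). ∎

*Proof of Theorem 2.3.* By scaling, it suffices to show that $\operatorname{Var}M=100$ is impossible when $A$ is below a constant depending on $d$. Suppose that $\operatorname{Var}M=100$. Lemma 4.1 and Theorem A.3(3) give
$$\mathbb P(M>m+2)>0.1,\qquad\mathbb P(M>m-1)\le0.9,\qquad\mathbb P(M>m+x)\le e^{1-x/10}.\tag{4.8}$$

We claim that there is $b=b(d)$ such that, for every $k$,
$$n_k(x)\le be^{-x/20}\quad(x\ge0)\qquad\text{if $A$ is small enough in terms of $k$ and $d$.}\tag{4.9}$$
Partition $\mathbb T$ into cubes of side $1/\ell$, with $\ell\ge\sqrt d\,2^k$ even. Split them by parity into $2^d$ classes, so that cubes in one class are at distance at least $1/\ell$. Let $g(y)=(1+y)_+\wedge1$, and let $Y=\sum_Bg(M(B)-m-x)$, summed over one class. By Lemma A.1,
$$\operatorname{Var}Y\le\mathbb EY+\ell^{2d}A\log(2+\ell)\le\mathbb EY+1$$
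for small $A$. Put $\pi=\mathbb P(M>m+x-1)\le0.9$. Since $\mathbb P(Y>0)\le\pi$, Cauchy–Schwarz gives
$$(\mathbb EY)^2\le\pi\big((\mathbb EY)^2+\mathbb EY+1\big).$$
Thus $\mathbb EY\le C\sqrt\pi$ with an absolute constant, and (4.9) follows.

Take $c=1/20$ and $\alpha=1/2$ in Proposition 4.3. Choose $\lambda$ with $b'e^{-\lambda}<0.1$, and then $k_0=k_*$. For small $A$, both conditions in (4.3) hold. Also $N\ge2^{k_0}$, because the Gaussian Poincaré inequality gives $100\le R_N(0)\le A\log(2+N)$. The proposition with $L=1$ contradicts (4.8). This proves the variance bound, and the tail bound follows from Theorem A.3(3). ∎

## 5. Proof of Theorem 2.1

By Theorem 2.3 and Lemma 3.2(1), the sequence $(\phi^N,u_N,\tau_N)$ is tight. Fix a subsequence with limit $(X,u,\tau)$. Then $\tau$ maximises $u$, and $\mathbb E\max u=0$ by uniform integrability. We couple $X$ to $W$ as in Section 3, with $(u,\tau)$ independent of $W$ given $X$.

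### 5.1. The conditional law of the extremes

The function $u-S_KX$ is stationary and independent of $S_KX$, since both properties pass to the limit. For a deterministic distribution $Y$, let $\Pi^K_Y$ be the law of $S_KY+(u-S_KX)$. Let $\mathcal D$ be the Borel set of those $Y$ for which $\Pi_Y=\lim_K\Pi_Y^K$ exists weakly. By martingale convergence, $X\in\mathcal D$ almost surely, and $\Pi_X$ is the conditional law of $u$ given $X$.

This version has two properties that hold without exceptional sets. It commutes with translations. Moreover, if $Y\in\mathcal D$ and $S_Kf\to f$ uniformly, then
$$Y+f\in\mathcal D,\quad\text{and }\Pi_{Y+f}\text{ is the image of }\Pi_Y\text{ under }u\mapsto u+f.\tag{5.1}$$
In particular, $X^*=X-\Theta\in\mathcal D$ almost surely.

**Lemma 5.1.** *Almost surely, under $\Pi_X$, the restrictions of $u$ to disjoint compact sets are independent.*

*Proof.* Let $O_1,O_2$ be open sets at distance $\delta>0$. Let $\Psi_i$ be a bounded Lipschitz function of finitely many variables $\max(u+\log f)\vee(-n)$, with $f\ge0$ continuous and supported in $O_i$. Such functionals are continuous on $\mathcal U$ and Lipschitz for the supremum norm on $O_i$. A countable family of them determines the law of $u$ on $O_i$. Let $\Phi$ be a bounded Lipschitz function of finitely many Fourier coefficients.

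Let $\tilde\phi^N$ be a copy of $\phi^N$ whose mode $\xi$ has correlation $\kappa(\xi/K)$ with that of $\phi^N$. Define $\tilde u_N$ and $\tilde X$ accordingly. The cross-covariance of $\phi^N$ and $\tilde\phi^N$ is $R_N*\rho_K$. By Lemma A.1,
$$\big|\mathbb E[\Phi(\phi^N)\Psi_1(u_N)(\Psi_2(u_N)-\Psi_2(\tilde u_N))]\big|\le C\max_{|x|\ge\delta}|R_N-R_N*\rho_K|+C\max_\xi(1-\kappa(\xi/K)),$$
where $\xi$ ranges over the modes used by $\Phi$. By Lemma 3.2, the right side vanishes as $N\to\infty$ and then $K\to\infty$.

The modes above $K$ of the two copies are independent. Hence, as $N\to\infty$,
$$\mathbb E[\Phi(\phi^N)\Psi_1(u_N)\Psi_2(\tilde u_N)]\to\mathbb E[\Phi(X)\,\Pi^K_X(\Psi_1)\,\Pi^K_{\tilde X}(\Psi_2)].$$
As $K\to\infty$, $\Pi^K_X(\Psi_i)\to\Pi_X(\Psi_i)$ in $L^2$. Also $F(\tilde X)\to F(X)$ in $L^2$ for every bounded measurable $F$, by approximation with continuous cylinder functions. Consequently
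$$\mathbb E[\Phi\Psi_1\Psi_2]=\mathbb E[\Phi\,\Pi_X(\Psi_1)\Pi_X(\Psi_2)].$$
Apply this to finite unions of sets from a countable base. ∎

**Lemma 5.2.** *Almost surely, $\Pi_X(u(z)>-\infty)=0$ for all $z\in\mathbb T$.*

*Proof.* By (5.1) we may replace $X$ by $X^*$. Fix $\delta>0$ and put
$$q_Y(z)=\sup\{h:\Pi_Y(u(z)\ge h)\ge\delta\}.$$
This function is upper semicontinuous and bounded above. Let $\bar q$ be the maximum of $q_{X^*}$, attained at a $W$-measurable point $z^*$. We must show that $\bar q=-\infty$ almost surely.

Resample $W$ on $\mathbb T\times(j-1,j]$. This replaces $\Delta_j$ by an independent copy $\Delta'_j$, and $\bar q$ by a variable $\bar q_j$. Any function of $W$ can be approximated in probability by $\mathcal F_n$-measurable functions. Hence $\bar q_j\to\bar q$ in probability, in $[-\infty,\infty)$. On the other hand, (5.1) gives
$$\bar q_j\ge\bar q-\Delta_j(z^*)+\Delta'_j(z^*).$$
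The variable $\Delta_j'(z^*)$ is standard Gaussian and independent of $W$. By Lemma 3.1, $\mathbb E|\Delta_j(z^*)|$ is bounded along a subsequence. If $\mathbb P(\bar q>-\infty)>0$, then $\mathbb P(\bar q_j\ge\bar q+1>-\infty)$ is bounded below along that subsequence. This is a contradiction. ∎

**Proposition 5.3.** *Given $X$, the points $(z,u(z))$ with $u(z)>-\infty$ form a Poisson process. Its intensity $\Lambda_X$ is finite on each $\mathbb T\times[h,\infty)$ and vanishes on each $\{z\}\times\mathbb R$. Moreover,*
$$\mathbb P(\tau\in dz,\ \max u\in dh\mid X)=e^{-\Lambda_X(\mathbb T\times(h,\infty))}\Lambda_X(dz,dh).\tag{5.2}$$

*Proof.* Work under $\Pi_X$ and fix $h$. By Lemma 5.2, $\mathbb T$ is covered by finitely many open sets, each of which meets the compact set $\{u\ge h\}$ with probability at most $1/2$. Suppose disjoint compact subsets of one of them are hit with probabilities $p_i$. Lemma 5.1 gives $\prod(1-p_i)\ge1/2$, so $\sum p_i\le\log2$.

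Splitting a fine grid into parity classes, we see that the expected number of cubes hit is bounded uniformly in the mesh. Thus $\mathbb E[\#\{u\ge h\}\mid X]<\infty$. By inner regularity of the intensity, independence extends to disjoint Borel sets. A marked point process with independent increments and no fixed atoms is Poisson [20, Theorem 12.10].

Next we show that the maximiser is unique. The set $\{\xi:\hat R(\xi)>0\}$ generates $\mathbb Z^d$, since otherwise $R$ would have a non-zero period. So for large $K$, the finite-dimensional space supporting $S_KX$ separates points of $\mathbb T$. On this space the function $f\mapsto\max(f+u-S_KX)$ is convex, and hence differentiable at $f=S_KX$ almost surely. Evaluation at any maximiser is a subgradient, which proves uniqueness. Now (5.2) is Mecke's formula. ∎

We define $\Lambda_Y$ in the same way for every $Y\in\mathcal D$ for which the sets $\{u\ge h\}$ have finite mean cardinality under $\Pi_Y$. By (5.1), $\Lambda_{Y+f}$ is the image of $\Lambda_Y$ under $(z,h)\mapsto(z,h+f(z))$.

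### 5.2. Exponential form of the intensity

**Proposition 5.4.** *There are a deterministic $\beta\in(0,\sqrt{2d}]$ and a finite, non-zero, atomless measure $Z_X$ such that $\Lambda_X=Z_X(dz)\otimes\beta e^{-\beta h}dh$ almost surely. Furthermore,*
$$(X*\rho_K)(\tau)/v_K\to\beta\quad\text{in }L^2.\tag{5.3}$$

*Proof.* Put $L_K(Y)=(Y*\rho_K)(0)/v_K$ and $\beta_K=\mathbb EL_K(X(\tau+\cdot))$. By Lemma 4.1(1) and Theorem A.3(2),
$$\operatorname{Var}\big((\phi^N*\rho_K)(\tau_N)\big)\le\operatorname{Var}\big((\phi^N*\rho_K)(0)\big).$$
Letting $N\to\infty$ and using $0\le\kappa\le1$, we obtain
$$\operatorname{Var}L_K(X(\tau+\cdot))\le\operatorname{Var}L_K(X)\le1/v_K\to0.\tag{5.4}$$
Lemma A.2 gives $\limsup|\beta_K|\le\sqrt{2d}$. Let $\beta$ be any limit point of $(\beta_K)$.

Define the $\sigma$-finite Palm measure
$$Q(F)=\mathbb E\int F(X(z+\cdot),h)\,\Lambda_X(dz,dh).$$
By (5.2), $Q$ is equivalent to the law of $(X(\tau+\cdot),\max u)$. So by (5.4), $L_K\to\beta$ holds $Q$-almost everywhere along a subsequence.

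Write $X'=X-S_KX$. Since $S_KX$ is stationary and independent of $X'$, (5.1) gives
$$Q(F)=\mathbb E\int F\big(S_KX+X'(z+\cdot),\ h+S_KX(0)\big)\,\Lambda_{X'}(dz,dh).$$
Fix $|s|\le1$ and let $f_K=s(R*\rho_K)/v_K$. Then $f_K(0)=s$ and $|f_K|\le1$. Also $f_K\to0$ off the origin and in each Fourier coefficient. The Cameron–Martin formula for $S_KX$ yields
$$Q\big(F(Y+f_K,h+s)\big)=Q\Big(F(Y,h)\,e^{sL_K(Y)-\frac{s^2}2\operatorname{Var}L_K(X)}\Big).\tag{5.5}$$

Let $F_0\ge0$ be a bounded continuous function of $h$ and of finitely many coefficients of $Y$, vanishing for $h\le-n$. Let $\chi(h)=(h+n+3)_+\wedge1$, and take $F=F_0\,e^{-\Lambda_Y(\chi)}$. The integrand on the left of (5.5) is bounded by
$$C\,\mathbf 1_{h\ge-n-1}\exp\big(-\Lambda_Y(\mathbb T\times[-n-1,\infty))\big).$$
This is $Q$-integrable, because $xe^{-x}\le1$. Since $\Lambda_Y(\{0\}\times\mathbb R)=0$, we have $\Lambda_{Y+f_K}(\chi)\to\Lambda_Y(\chi)$. Dominated convergence on the left of (5.5) and Fatou's lemma on the right give
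$$Q(F(Y,h+s))\ge e^{\beta s}Q(F(Y,h)).\tag{5.6}$$

Both sides are integrals of $F_0$ against finite measures on $\{h>-n\}$. So (5.6) extends to Borel $F_0\ge0$, and then to all Borel $F\ge0$. Using both $s$ and $-s$, we get equality. By stationarity,
$$\mathbb E\int G(X,z,h)\,d\Lambda_X=\int_{\mathbb T}Q\big(G(Y(\cdot-z),z,h)\big)\,dz$$
for all Borel $G\ge0$. Hence shifting $h$ by $s$ inside $G$ multiplies the left side by $e^{\beta s}$. It follows that, almost surely,
$$\Lambda_X(\cdot\times[h,\infty))=e^{-\beta h}Z_X,\qquad Z_X:=\Lambda_X(\cdot\times[0,\infty)).$$
The measure $Z_X$ is finite and atomless by Proposition 5.3. It is non-zero because $u\not\equiv-\infty$. Letting $h\to\infty$ shows that $\beta>0$. Finally, $\Lambda_X$ determines $\beta$. Thus $\beta_K\to\beta$, and (5.3) follows from (5.4). ∎

### 5.3. Identification of the random shift

By (5.1), $Z_{Y+f}=e^{\beta f}Z_Y$ whenever $\Lambda_Y$ has the above form and $S_Kf\to f$ uniformly. Set
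$$Z^*=Z_{X^*}=e^{-\beta\Theta}Z_X,\qquad Z^{(t)}=Z_{X^*-X^*_t}=e^{-\beta X^*_t}Z^*.$$

**Lemma 5.5.**

1. *$Z^{(t)}$ is a translation covariant function of $W$ restricted to $\mathbb T\times(t,\infty)$.*
2. *The restrictions of $Z^{(t)}$ to two sets at distance at least $e^{-t}$ are independent.*
3. *The law of $(W,\tau)$ is equivalent to $\mathbb P(dW)Z^*(dz)$, and $X^*_t(\tau)/t\to\beta$ in probability.*

*Proof.* Item 1 holds by definition. For 2, let $O$ be open and let
$$E=\{(y,s):s>t,\ \operatorname{dist}(y,O)>e^{-t}/8\}.$$
Shifting $W$ by $w\in C_c^\infty(E)$ adds to $X^*-X^*_t$ a smooth function that vanishes on $O$. So it leaves the pair $(Z^{(t)}|_O,W|_{E^c})$ unchanged. By Cameron–Martin, every bounded function $G$ of this pair satisfies $\mathbb E[Ge^{W(w)-\|w\|^2/2}]=\mathbb EG$. The pair is therefore independent of $W|_E$. As it is a function of $W$, it is a function of $W|_{E^c}$. This gives 2.

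By (5.2), the conditional law of $\tau$ given $W$ is $Z_X/Z_X(\mathbb T)$. Item 3 now follows from (5.3) and Lemma 3.2(3). ∎

The following proposition is deduced from these properties in Appendix B.

**Proposition 5.6.** *There is a deterministic $c>0$ such that $Z^*=c\mathcal M^*_\beta$ almost surely.*

*Proof of Theorem 2.1.* Propositions 5.3, 5.4 and 5.6 give the Poisson process, with $Z_X=c\mathcal M_\beta$ for some constant $c$. Hence
$$\beta\max u=G+\log c+\log\mathcal M_\beta(\mathbb T),$$
where $G$ is a standard Gumbel variable independent of $X$. Since $\mathbb E\max u=0$, we have $c=c_\beta$. The statement on $\tau_N$ follows from (5.2). ∎

## 6. Proof of Theorem 2.2

*The lower bound.* Suppose that $\beta<\sqrt{2d/A^+}$. Choose $\lambda>\beta$ and $\alpha<1$ with $A^+<2d\alpha/\lambda^2$. The first condition in (4.3) then holds if $k_0$ is large and $N$ is large given $k_0$.

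By (A2), $A^+\ge1$. So $\beta$ is subcritical, and $\bar Z=\mathbb EZ_X(\mathbb T)$ is finite. For a closed cube $B$, Theorem 2.1 gives
$$\limsup_N\mathbb P(M_N(B)\ge m_N+x)\le\bar Z\,|B|\,e^{-\beta x}.$$
Summing over a partition, $\limsup_Nn_k(x)\le\bar Ze^{-\beta x}$ for fixed $k$ and $x$. By Theorem 2.3, there is also $c\in(0,\beta)$ with $n_k(x)\le C2^{kd}e^{-2cx}$ for all $N$, $k$ and $x\ge0$.

Use the second bound when $C2^{kd}e^{-cx}\le1$, and the first at the finitely many remaining integers $x\ge0$. For each $k$ and all large $N$, this gives $n_k(x)\le be^{-cx}$ on $[0,\infty)$, where $b=1+2e^\beta\bar Z$ does not depend on $k$. Proposition 4.3 now yields $\mathbb P(\max u>x+1)\le b'e^{-\lambda x}$. This contradicts (2.1), which gives $\mathbb P(\max u>x)\ge c'e^{-\beta x}$ for $x\ge0$.

*The upper bound.* We first record a comparison principle. Let $(Y,\phi^N)$ be jointly stationary, centred and Gaussian, and put
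$$D_Y(x)=\operatorname{Cov}\big(Y(0),\phi^N(0)-\phi^N(x)\big).$$
Then
$$D_Y\ge0\quad\Longrightarrow\quad\mathbb EY(\tau_N)\ge0.\tag{6.1}$$
Indeed, let $v,v'$ be independent samples from the Gibbs measure proportional to $e^{\nu\phi^N}$. Gaussian integration by parts gives $\mathbb EY(v)=\nu\,\mathbb ED_Y(v'-v)\ge0$. Now let $\nu\to\infty$.

We may assume $A^->0$. Choose $r=r(N)\to0$ such that $V=V_N(r)$ satisfies $\liminf V/\log(1/r)\ge A^-$. Let $B$ be a lattice cube with $(rN)^d$ points, and put
$$Y(v)=V^{-1}(rN)^{-2d}\sum_{w,w'\in B}\phi^N(v+w-w').$$
Then $1-D_Y$ is the correlation function of the averages over translates of $B$. So $D_Y\ge0$. By (A1) and $V\to\infty$, we have $D_Y\ge1-o(1)$ outside any fixed neighbourhood of $0$.

The field $VY$ is itself a box average of these averages. Hence its variance is at most $V$, and its increments over distance $y$ have standard deviation at most $C\sqrt V\,y/r$. Lemma A.2 gives
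$$\limsup_N\mathbb EY(\tau_N)\le\sqrt{2d/A^-}.\tag{6.2}$$

Next let $Y_K=\phi^N*\rho_K$, so that
$$D_{Y_K}(x)=\sum_\xi\kappa(\xi/K)\hat R_N(\xi)(1-\cos2\pi\xi\cdot x).$$
Fix large $K$ and $K'$. By Lemma 3.2, for large $N$,
$$D_{Y_K}(x)\le\min(v_K+C,\ C_K|x|^2),\qquad D_{Y_{K'}}(x)\ge cK'^2|x|^2\quad\text{if }|x|\le1/K'.$$
Distinguishing $|x|\le1/K'$ from $|x|>1/K'$, we obtain, for large $N$,
$$D_{Y_K}\le(v_K+C+1)D_Y+C'_KK'^{-2}D_{Y_{K'}}\quad\text{on }\mathbb T_N.$$
Apply (6.1) to the corresponding linear combination of fields, and let $N\to\infty$. By (6.2),
$$\beta_Kv_K\le(v_K+C+1)\sqrt{2d/A^-}+C'_KK'^{-2}\beta_{K'}v_{K'}.$$
The last term vanishes as $K'\to\infty$. Dividing by $v_K$ and letting $K\to\infty$ gives $\beta\le\sqrt{2d/A^-}$.

Since $\beta$ determines the law of $(X,u)$, the convergence statements follow. ∎

*Proof of Corollary 2.4.* The local limit theorem and the standard heat kernel bounds give
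$$\int_0^\infty\Big|q^N_t(x)-\frac1{4\pi t}\mathbf 1_{[|x|_N^2,\,1]}(t)\Big|\,dt\le C.$$
The covariance of $\psi^N$ is therefore
$$\log N\cdot\mathcal I_{\sigma^2}\Big(\frac{\log(1/|x|_N)}{\log N}\Big)+O(1).$$
By dominated convergence, it tends to $\sigma^2(0)R$ uniformly away from $0$, where $R$ is $2\pi$ times the Green function of $\mathbb T$. So $\psi^N/\sigma(0)$ satisfies Assumption 1, with $A^+\le\bar\sigma^2/\sigma^2(0)$. Cubes of side about $N^{-s}$, for fixed $s\in(0,1]$, give $A^-\ge\bar\sigma^2/\sigma^2(0)$. Apply Theorem 2.2. ∎

*Proof of Corollary 2.5.* Remy [29] proved that, for $0<\beta\le\sqrt2$, the mass $\mathcal M_\beta(\mathbb T)$ is distributed as a constant multiple of $E^{-\beta^2/2}$, with $E$ standard exponential. Insert this in (2.1), and recall that every $\beta$ occurs. ∎

## Appendix A. Gaussian comparison and log-concavity

**Lemma A.1.** *Let $(Y_1,Y_2)$ and $(Y_1',Y_2')$ be centred Gaussian vectors, with $Y_i$ and $Y_i'$ equal in law. Let $\Sigma$ be the cross-covariance of the first pair minus that of the second. If $f_1,f_2$ are $1$-Lipschitz for the supremum norm, then*
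$$\big|\mathbb Ef_1(Y_1)f_2(Y_2)-\mathbb Ef_1(Y'_1)f_2(Y'_2)\big|\le\max|\Sigma_{vw}|.$$
*If both functions are non-decreasing, the difference is at most $\max(\Sigma_{vw})_+$.*

*Proof.* Smooth the functions and interpolate the covariance linearly. The derivative of the expectation is $\sum\Sigma_{vw}\mathbb E[\partial_vf_1\,\partial_wf_2]$, and both gradients have $\ell^1$-norm at most $1$. ∎

**Lemma A.2.** *Let $Y$ be a centred Gaussian field on a subset of $\mathbb T$, with $\operatorname{Var}Y(z)\le V$ and $\|Y(z)-Y(z')\|_2\le C\sqrt V|z-z'|/r$. Then, as $r\to0$,*
$$\mathbb E\max|Y|\le(1+o(1))\sqrt{2dV\log(1/r)}.$$

*Proof.* Use the union bound on a net of mesh $r/\log(1/r)$. By Dudley's entropy bound, the oscillation at that mesh has mean $O(\sqrt V)$. ∎

**Theorem A.3.**

1. (Prékopa [28]) *Marginals of log-concave functions are log-concave.*
2. (Brascamp–Lieb [8]) *Conditioning a Gaussian vector on a convex set of positive probability does not increase the variance of any linear functional.*
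3. ([23, Lemmas 5.4, 5.5 and 5.7]) *A real log-concave variable with mean $0$ and variance $1$ has density at most $1$. It gives mass at least $1/e$ to each of the two half-lines at $0$, and mass at most $e^{1-t}$ to the complement of $[-t,t]$.*

## Appendix B. Proof of Proposition 5.6

Fix $a\ge1$. Put $\gamma=d/\beta+\beta/2\ge\sqrt{2d}$, $\theta=\gamma-\beta\ge0$ and $\varepsilon=\beta/8$. Note that $\theta=0$ exactly in the critical case. Define
$$U_t(z)=a+\gamma t-X^*_t(z),\qquad G_t=\{z:U_s(z)>0\ \forall s\le t\},\qquad G=\bigcap_tG_t.$$
The choice of $\gamma$ gives
$$\mathcal E_t=e^{d\cdot t}\,e^{\beta(a-U_t)}.\tag{B.1}$$
Let $\mathbf P_r$ be the law of a Brownian motion $U$ with drift $\theta$ started at $r$, and let $\zeta$ be its hitting time of $0$. Weighting by $\mathcal E_t(z)$ gives $U(z)$ the law $\mathbf P_a$ on $[0,t]$. We write $B$ for a standard Brownian motion. Constants may depend on $a$, $\beta$ and $d$.

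**Lemma B.1.** *Let $t$ be large, and let $g\ge0$ be non-decreasing on $(0,\infty)$ and constant on $[(\theta+\varepsilon)t,\infty)$. Then $S=\int_{G_t}\mathcal E_t\,g(U_t)\,dz$ satisfies $\|S\|_2\le C\,\mathbb ES$, uniformly in $t$ and $g$.*

*Proof.* By Minkowski's inequality, we may take $g=\mathbf 1_{[y,\infty)}$ with $0\le y\le(\theta+\varepsilon)t$. Put
$$h_s(r)=\mathbf P_r(U_{t-s}\ge y,\ \zeta>t-s),\qquad I_s(z)=\mathbf 1_{G_s}(z)\,\mathcal E_s(z)\,\frac{h_s(U_s(z))}{h_0(a)}.$$
Then $I_s(z)$ is a martingale with mean $1$, and $S/\mathbb ES=\int I_t\,dz$. For $s=t\wedge\log_+(1/|z-z'|)$, independence of the later increments and Cauchy–Schwarz give
$$\mathbb E[I_t(z)I_t(z')]=\mathbb E[I_s(z)I_s(z')]\le\mathbb EI_s(0)^2.$$
Integrating in polar coordinates and using (B.1), we get
$$\frac{\mathbb ES^2}{(\mathbb ES)^2}\le C\Big(1+b_t+\int_0^tb_s\,\mathrm ds\Big),\qquad b_s=\mathbf E_a\Big[e^{-\beta U_s}\frac{h_s(U_s)^2}{h_0(a)^2};\ \zeta>s\Big].\tag{B.2}$$

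Suppose $\theta=0$. By reflection, $h_s(r)=\mathbb P(|B_{t-s}-y|\le r)$. Since $(y-r)_+^2\ge y^2-2yr$ and $y\le\varepsilon t$,
$$h_s(r)\le\frac{C(1+r)}{\sqrt{1+t-s}}\,e^{-y^2/2t+\varepsilon r},\qquad h_0(a)\ge\frac c{\sqrt t}\,e^{-y^2/2t}.$$
The killed transition density from $a$ to $r$ is at most $Crs^{-3/2}$. Hence
$$b_s\le C(1+s)^{-3/2}\frac t{1+t-s},$$
and (B.2) is bounded.

Suppose $\theta>0$, and put $y'=y-\theta t\le\varepsilon t$. The FKG inequality and $\mathbf P_a(\zeta=\infty)>0$ give $h_0(a)\ge c\,\mathbb P(B_t\ge y')$. Adding an independent increment, which is non-negative with probability at least $1/2$, gives $h_s(r)\le2\,\mathbb P(B_t\ge y'-r)$. The hazard rate of $B_t$ on $(-\infty,y']$ is at most $\varepsilon+t^{-1/2}\le2\varepsilon$. Thus $h_s(r)/h_0(a)\le Ce^{2\varepsilon r}$. Consequently $b_s\le C\,\mathbf E_a[e^{-\beta U_s/2};\zeta>s]$, which decays exponentially in $s$. ∎

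**Lemma B.2.** *$\mathbb EZ^*(G)<\infty$.*

*Proof.* Consider the set
$$T_t=\big\{z:\ e^{\beta X^*_t(z)}Z^{(t)}(B(z,e^{-t}))\le1\big\}.$$
By Lemma 5.5(1),
$$\Sigma_t:=\mathbb E[Z^*(T_t)\mid\mathcal F_t]=\int\mathcal E_t\,g_t(U_t)\,dz,$$
where
$$g_t(y)=e^{\beta^2t/2}\,\mathbb E\int\mathbf 1\big\{Z^{(t)}(B(z,e^{-t}))\le e^{\beta(y-a-\gamma t)}\big\}\,Z^{(t)}(dz)$$
is finite and non-decreasing.

We first show that $(\Sigma_t)$ is tight. Partition $\mathbb T$ into equal cubes $P$ of diameter less than, and comparable to, $e^{-t}$. The definition of $T_t$ gives $Z^*(T_t\cap P)\le1$. By Lemma 5.5(2), given $\mathcal F_t$, each of these masses is uncorrelated with all but boundedly many others. So the conditional variance of $Z^*(T_t)$ is at most $C\Sigma_t$. For large $L$, Chebyshev's inequality gives
$$\mathbb P(\Sigma_t\ge L)\le2\,\mathbb P(Z^*(\mathbb T)\ge L/2),$$
which proves tightness.

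Now set
$$\Sigma'_t=\int_{G_t}\mathcal E_t\,g_t\big(U_t\wedge(\theta+\varepsilon)t\big)\,dz\le\Sigma_t.$$
By Lemma B.1 and the Paley–Zygmund inequality, $\mathbb P(\Sigma_t'\ge\mathbb E\Sigma'_t/2)\ge c$. Tightness therefore forces $\mathbb E\Sigma'_t$ to stay bounded. In particular,
$$\mathbb EZ^*\big(G_t\cap T_t\cap\{U_t\le(\theta+\varepsilon)t\}\big)\le\mathbb E\Sigma'_t\le C.\tag{B.3}$$

It remains to remove the two truncations. By Lemma 5.5(3), $U_t(\tau)/t\to\theta$ in probability. For integer $t$, put $o_t=\sum_{j\le t}e^{j-t}J_j(\tau)$. This bounds $|X^*_t-X^*_t(\tau)|$ on $B(\tau,e^{-t})$, so
$$e^{\beta X^*_t(\tau)}Z^{(t)}(B(\tau,e^{-t}))\le e^{\beta o_t}Z^*(B(\tau,e^{-t})).$$
By Lemma 3.1, $\sum_{t\le n}\mathbb Eo_t\le Cn$. Hence $\mathbb Eo_t$ is bounded along a subsequence. Since $Z^*$ has no atoms, $\mathbb P(\tau\in T_t)\to1$ along it.

Pass to a further subsequence along which both truncations are eventually satisfied at $\tau$, almost surely. By Lemma 5.5(3), the same holds for $\mathbb P(dW)Z^*(dz)$-almost every $(W,z)$. Fatou's lemma and (B.3) finish the proof. ∎

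*Proof of Proposition 5.6.* By Lemma 5.5(1),
$$\mathbb E[\mathbf 1_G(z)Z^*(dz)\mid\mathcal F_t]=\mathbf 1_{G_t}(z)\,\mathcal E_t(z)\,\ell_t(U_t(z))\,dz,\tag{B.4}$$
where the function
$$\ell_t(r)=e^{\beta^2t/2}\,\mathbb EZ^{(t)}\big(\{z:X^*_s(z)-X^*_t(z)<r+\gamma(s-t)\ \forall s\ge t\}\big)$$
does not depend on $a$.

By Lemma B.2, $\mu=\mathbf 1_G(z)Z^*(dz)\mathbb P(dW)$ is a finite measure. By (B.4), the path $(U_s(z))_{s\le t}$ has distribution $\ell_t(U_t)\mathbf 1_{\zeta>t}\,d\mathbf P_a$ under $\mu$. Let
$$p_t(r,y)=\sqrt{\frac2{\pi t}}\,e^{-(r^2+y^2)/2t}\sinh\frac{ry}t$$
be the density of driftless Brownian motion killed at $0$. Under $\mu$ and given $U_t=y$, the variable $U_s$ has density $p_s(a,r)p_{t-s}(r,y)/p_t(a,y)$. As $t\to\infty$ with $y/t\to\theta$, this converges to
$$p_s(a,r)\,e^{-\theta^2s/2}\,\frac{\sinh\theta r}{\sinh\theta a},\tag{B.5}$$
where the ratio is read as $r/a$ if $\theta=0$. The limit is a probability density, so the convergence holds in $L^1$ by Scheffé's lemma. By Lemma 5.5(3), $U_t/t\to\theta$ in $\mu$-measure. Hence the density of $U_s$ under $\mu$ is $\mathbb EZ^*(G)$ times (B.5).

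By (B.4), the same density equals $\ell_s(r)p_s(a,r)e^{\theta(r-a)-\theta^2s/2}$. Therefore, for almost every $r$,
$$\ell_s(r)=c\,w(r),\qquad w(r)=\begin{cases}1-e^{-2\theta r},&\theta>0,\\ r,&\theta=0.\end{cases}$$
The constant $c=\mathbb EZ^*(G)/w(a)$ does not depend on $s$. It does not depend on $a$ either, because $\ell_s$ does not.

Since $Z^*$ is $W$-measurable, martingale convergence in (B.4) gives, for continuous $f$,
$$\int_Gf\,dZ^*=c\lim_{t\to\infty}\int_{G_t}f\,\mathcal E_t\,w(U_t)\,dz\quad\text{almost surely}.$$
By (F1), almost surely $G=\mathbb T$ for all large integers $a$, and $\min U_t\to\infty$. If $\theta>0$, then $w(U_t)\to1$ uniformly. If $\theta=0$, then $w(U_t)=a+\beta t-X^*_t$. In both cases, (F2) identifies the limit as a deterministic multiple of $\int f\,d\mathcal M^*_\beta$, the same for all $a$. Finally, $c>0$ because $Z^*\ne0$. ∎

## References

1. L.-P. Arguin and F. Ouimet. Extremes of the two-dimensional Gaussian free field with scale-dependent variance. *ALEA* 13, 2016.
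2. L.-P. Arguin and O. Zindy. Poisson–Dirichlet statistics for the extremes of the two-dimensional discrete Gaussian free field. *Electron. J. Probab.* 20, 2015.
3. N. Berestycki. An elementary approach to Gaussian multiplicative chaos. *Electron. Commun. Probab.* 22, 2017.
4. M. Biskup and O. Louidor. Extreme local extrema of two-dimensional discrete Gaussian free field. *Comm. Math. Phys.* 345, 2016.
5. A. Bovier and L. Hartung. Variable speed branching Brownian motion 1. Extremal processes in the weak correlation regime. *ALEA* 12, 2015.
6. M. Bramson, J. Ding and O. Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. *Comm. Pure Appl. Math.* 69, 2016.
7. M. Bramson and O. Zeitouni. Tightness of the recentered maximum of the two-dimensional discrete Gaussian free field. *Comm. Pure Appl. Math.* 65, 2012.
8. H. J. Brascamp and E. H. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22, 1976.
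9. D. Carpentier and P. Le Doussal. Glass transition of a particle in a random potential, front selection in nonlinear renormalization group, and entropic phenomena in Liouville and sinh-Gordon models. *Phys. Rev. E* 63, 2001.
10. S. Chatterjee. *Superconcentration and Related Topics*. Springer, 2014.
11. J. Ding, R. Roy and O. Zeitouni. Convergence of the centered maximum of log-correlated Gaussian fields. *Ann. Probab.* 45, 2017.
12. B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas. Critical Gaussian multiplicative chaos: convergence of the derivative martingale. *Ann. Probab.* 42, 2014.
13. R. Durrett and T. M. Liggett. Fixed points of the smoothing transformation. *Z. Wahrsch. Verw. Gebiete* 64, 1983.
14. M. Fels. Extremes of the 2d scale-inhomogeneous discrete Gaussian free field: Sub-leading order and exponential tails. arXiv:1910.09915.
15. M. Fels and L. Hartung. Extremes of the 2d scale-inhomogeneous discrete Gaussian free field: Convergence of the maximum in the regime of weak correlations. arXiv:1912.13184.
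16. M. Fels and L. Hartung. Extremes of the 2d scale-inhomogeneous discrete Gaussian free field: Extremal process in the weakly correlated regime. arXiv:2002.00925.
17. Y. V. Fyodorov and J.-P. Bouchaud. Freezing and extreme-value statistics in a random energy model with logarithmically correlated potential. *J. Phys. A* 41, 2008.
18. Y. V. Fyodorov, P. Le Doussal and A. Rosso. Freezing transition in decaying Burgers turbulence and random matrix dualities. *Europhys. Lett.* 90, 2010.
19. J. Junnila, E. Saksman and C. Webb. Decompositions of log-correlated fields with applications. *Ann. Appl. Probab.* 29, 2019.
20. O. Kallenberg. *Foundations of Modern Probability*, 2nd edition. Springer, 2002.
21. H. Lacoin. Critical Gaussian multiplicative chaos revisited. arXiv:2209.06683.
22. J. Li and S. Muirhead. The maximum of a strongly correlated Gaussian process. arXiv:2605.20700.
23. L. Lovász and S. Vempala. The geometry of logconcave functions and sampling algorithms. *Random Structures Algorithms* 30, 2007.
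24. T. Madaule. Maximum of a log-correlated Gaussian field. *Ann. Inst. H. Poincaré Probab. Statist.* 51, 2015.
25. P. Maillard and O. Zeitouni. Slowdown in branching Brownian motion with inhomogeneous variance. *Ann. Inst. H. Poincaré Probab. Statist.* 52, 2016.
26. Y. Mittal and D. Ylvisaker. Limit distributions for the maxima of stationary Gaussian processes. *Stochastic Process. Appl.* 3, 1975.
27. J. Neveu. Sur l'espérance conditionnelle par rapport à un mouvement brownien. *Ann. Inst. H. Poincaré B* 12, 1976.
28. A. Prékopa. On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* 34, 1973.
29. G. Remy. The Fyodorov–Bouchaud formula and Liouville conformal field theory. *Duke Math. J.* 169, 2020.
30. F. Schweiger and O. Zeitouni. The maximum of log-correlated Gaussian fields in random environments. arXiv:2205.07210.
31. A. Shamov. On Gaussian multiplicative chaos. *J. Funct. Anal.* 270, 2016.
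32. K. Tanguy. Some superconcentration inequalities for extrema of stationary Gaussian processes. arXiv:1503.06563.
33. Z. Xie. Extrema of cooling branching Brownian motion and related Gaussian fields. arXiv:2606.19207.
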